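\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\V}{\mathbb V}
\newcommand{\qp}{\Q_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\rbar}{\overline r}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\Ht}{\widetilde H}
\newcommand{\und}{\underline}
\newcommand{\ilim}{\varinjlim}
\newcommand{\plim}{\varprojlim}
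\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Igs}{Igs}

\theoremstyle{plain}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title[Local-global compatibility for Shimura varieties of Hodge type]{On mod $p$ and $p$-adic local-global compatibility for Shimura varieties of Hodge type}
\author{Claude}
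\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Shimura variety of Hodge type whose group $G$ is quasi-split at $p$. We construct functors from smooth $p$-power torsion representations of $G(\qp)$ to local Galois representations, and compute them on the first non-zero completed cohomology group at any maximal ideal of the Hecke algebra. We deduce that if an ordinary Hecke eigenspace has the form $\rho\otimes\pi$, then the $G(\qp)$-representation $\pi$ determines the indecomposable summands of the local Galois representation $\rho$. This holds both mod $p$ and $p$-adically, for every $p$, in every rank, with arbitrary ramification, and without any genericity condition on $\rho$. For Siegel threefolds we recover the isomorphism class of $\rho$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and statement of main results}\label{sec:intro}

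Let $G$ be a connected reductive group over $\qp$. Beyond $\GL_2(\qp)$ and its close relatives, the mod $p$ and $p$-adic Langlands correspondences for $G$ are studied through global candidates, namely Hecke eigenspaces in cohomology with infinite level at $p$. A basic test of such a candidate is whether it remembers the local Galois representation.

Herzig, Le and Morra \cite{HLM} showed that it does for $\GL_3(\qp)$, when the mod $p$ Galois representation is upper-triangular, maximally non-split and generic. Their method locates the parameter of the Galois representation in an identity between group algebra operators. It was extended to $\GL_n(\qp)$ in the ordinary case \cite{PQ}, to generic Fontaine--Laffaille representations over unramified fields \cite{LLMPQ}, and to $\GSp_4(\qp)$ in the ordinary case \cite{EL}. These results need $p$ large, an unramified group, a generic Galois representation, and explicit computations that depend on the group. Scholze \cite{SchLT} settled the question for $\GL_2$ over any $p$-adic field by means of the Lubin--Tate tower, a tool specific to $\GL_n$; see \cite{LQ} for $n>2$. In characteristic zero, Ding \cite{Ding} recovers the Hodge filtration of generic non-critical crystabelline representations for $\GL_n(\qp)$. To our knowledge, \cite{EL} is the only earlier mod $p$ result outside type $A$.

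We give an argument that does not depend on the group. Let $(\mathsf G,\mathsf X)$ be a Shimura datum of Hodge type such that $G=\mathsf G_{\qp}$ is quasi-split, with Borel subgroup $B=TN$. Let $E$ be the completion of the reflex field at a place above $p$, and let $\mu$ be the dominant conjugate of the inverse of the Hodge cocharacter. We call $(G,\mu)$ the \emph{local datum}. Fix a finite extension $L/\qp$ with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. For a neat tame level $K^p$ put
\[
\Ht^i_c(\cO/\varpi^k)=\ilim_{K_p}H^i_c(\Sh_{K^pK_p,\overline E},\cO/\varpi^k),\qquad
\Ht^i_c(L)=\Bigl(\plim_k\Ht^i_c(\cO/\varpi^k)\Bigr)[1/p].
\]
Let $\T$ be a commutative $\cO$-algebra of Hecke operators of level $K^p$, and let $\m\subseteq\T$ be a maximal ideal with residue field $\F$. Let $q$ be the smallest integer with $\Ht^q_c(\F)_\m\ne0$. We refer to all of these choices as a \emph{global setting}. When the torsion vanishing theorems \cite{HL}, \cite{YZ} apply to a non-Eisenstein $\m$, the integer $q$ is the middle degree.

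The groups $G_E=\Gal(\overline E/E)$ and $G(\qp)$ both act on the eigenspace of $\m$. In the first theorem we assume that the two actions separate:
\begin{equation}\label{eq:typic}
\Ht^q_c(\F)[\m]\cong\rhobar\otimes_\F\pi,\qquad \dim_\F\rhobar<\infty .
\end{equation}
This is the expected shape when the global Galois representation in cohomology is absolutely irreducible; we recall the standard argument in \S\ref{sec:siegel}. Up to twist and duality, $\rhobar$ is then the standard representation of the local Langlands parameter for unitary groups of signature $(n-1,1)$ and for spin groups of signature $(n,2)$. It is the spin representation for Siegel varieties. We call $\pi$ \emph{ordinary} if the $U_p$-operator attached to $B$ has a non-zero eigenvalue on it (Definition~\ref{df:ordinary}).

\begin{ithm}[Thm.\ \ref{thm:modp}]\label{ithm:A}
Consider two global settings with the same local datum, whose eigenspaces are $\rhobar\otimes\pi$ and $\rhobar'\otimes\pi'$. Suppose that $\pi$ is ordinary and that $\pi\cong\pi'$ as representations of $B(\qp)$. Then $\rhobar$ and $\rhobar'$ have the same indecomposable direct summands, up to multiplicity. In particular, $\rhobar\cong\rhobar'$ if they have the same dimension and $\rhobar$ has no repeated summand.
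\end{ithm}

The last condition holds if $\rhobar$ is maximally non-split, or if its Jordan--H\"older factors are distinct. There is no hypothesis on $p$, on the ramification of $G$, or on the inertial weights of $\rhobar$.

The same proof works in characteristic zero. Let $\p\subseteq\m$ be an ideal with $\T/\p=\cO$, and suppose that
\begin{equation}\label{eq:typic0}
\Ht^q_c(L)[\p]\cong\rho\otimes_L\Pi\ne0,\qquad\dim_L\rho<\infty,
\end{equation}
where $\Pi$ is a unitary Banach representation of $G(\qp)$.

\begin{ithm}[Thm.\ \ref{thm:padic}]\label{ithm:B}
Theorem~\ref{ithm:A} holds with $\rho$ and $\Pi$ in place of $\rhobar$ and $\pi$.
\end{ithm}

Thus, in the absence of repeated summands, an ordinary $\Pi$ determines the entire Hodge filtration and all the $\cL$-invariants of a de Rham $\rho$. The theorem also applies to non-classical points of Hida families.

For $\GSp_4$ the question of multiplicities disappears.

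\begin{ithm}[Thm.\ \ref{thm:siegel}]\label{ithm:C}
Let $\mathsf G=\GSp_4$ over $\Q$. Let $\m$ be attached to an absolutely irreducible $\rbar:G_\Q\to\GSp_4(\F)$, and assume that the mod $p$ cohomology at finite level, localized at $\m$, lies in degree $3$. If
\[
\pi(\rbar)=\Hom_{G_\Q}\bigl(\rbar,\Ht^3_c(\F)[\m]\bigr)
\]
is ordinary, then this representation of $\GSp_4(\qp)$ determines $\rbar|_{G_{\qp}}$ up to isomorphism. The analogous statement holds for lifts of $\rbar$ to $\GSp_4(\cO)$.
\end{ithm}

Ordinarity is used only to show that a certain Whittaker module of $\pi$ is non-zero, and we prove the theorems under this weaker assumption. It also holds for some non-ordinary $\pi$ (Proposition~\ref{prop:supersingular}). We expect it for every non-Eisenstein $\m$, but we have not been able to prove this. We do not address the converse problem, whether $\rhobar$ determines $\pi$ (see \cite{local}). Finally, \cite{HLM}, \cite{PQ} and \cite{EL} work with groups that are compact at infinity, so their theorems are not formally special cases of ours.

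\subsection{Methods used}

We use no integral $p$-adic Hodge theory, Serre weights or patching. For a smooth representation $\pi$ of $G(\qp)$ over $\cO/\varpi^k$ and a smooth character $\chi$ of $N(\qp)$, consider the Whittaker module
\[
W_\chi(\pi)=\ilim_m(\pi\otimes\chi)^{N_m}.
\]
Here $N_m$ runs through larger and larger compact open subgroups of $N(\qp)$, and the transition maps are traces. Our characters take values in rings such as $\cO_{\mathbb C_p}/\varpi^k$. They come from sections of line bundles on the Fargues--Fontaine curve, so each of them has a divisor. We fix one character $\chi_0$ and put $W=W_{\chi_0}$.

By moving the part of the divisor of $\chi_0$ singled out by $\mu$, we obtain a family of Whittaker modules over a space that carries a natural $G_E$-torsor. For each finite Galois extension $E'/E$ the family yields a representation $\V_{E'}(\pi)$ of $\Gal(E'/E)$. The additive functor $\V_{E'}$ is purely local and only uses the action of $B(\qp)$. Our main technical result needs neither ordinarity nor \eqref{eq:typic}.

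\begin{ithm}[Thm.\ \ref{thm:exchange}]\label{ithm:D}
In any global setting, let $I\subseteq\T$ be an ideal and put $H=\Ht^q_c(\cO/\varpi^k)_\m[I]$. There is a $\Gal(E'/E)$-equivariant almost isomorphism
\[
\V_{E'}(H)\cong W(H)_{G_{E'}} .
\]
The Galois action on the left is built from the action of $G(\qp)$ on $H$. The one on the right is the Galois action on \'etale cohomology.
\end{ithm}

The proof rests on a symmetry. A point $x$ of the Fargues--Fontaine curve is an untilt, and one can compute the cohomology of the Shimura variety over any untilt. Suppose that $x$ avoids the divisor of $\chi$. We show that only the open Bruhat cell of the Hodge--Tate period domain then contributes to $W_\chi(H)$. By the existence of the Igusa stack \cite{Zhang}, \cite{DHKZ}, \cite{Kim}, the contribution of this cell does not distinguish the untilt $x$ from a point $y$ in the divisor of $\chi$. Moving the untilt gives the Galois action on cohomology, while moving the divisor gives $\V_{E'}$. Exchanging $x$ and $y$ identifies the two.

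Several ideas come from elsewhere. The symmetry between a Hecke modification and the points of a divisor underlies the constructions of Drinfeld \cite{Dr} and Laumon \cite{Lau} over function fields. The vanishing on the other cells imitates the simplest case of the geometric Casselman--Shalika formula \cite{FGV}. An $\ell$-adic version of Laumon's construction on the Fargues--Fontaine curve is proposed in \cite{AL}. Our functor is a relative of those of Colmez \cite{Col} and Breuil \cite{Br}, and characters of $N$ are related to divisors on the curve for $\GL_2$ in \cite{BHHMS}. For modular curves, the expected value of Colmez's functor on cohomology is given by Emerton's theorem \cite{EmLG}.

\subsection{Notation}

Let $C=\mathbb C_p$, and fix an embedding $L\subseteq C$ and an integer $k\ge1$. Put $\cO_k=\cO/\varpi^k$ and $\Lambda=\cO_C/\varpi^k$. Modules over $\Lambda$ are regarded as almost modules with respect to the maximal ideal $\m_C$ of $\cO_C$. All stacks are small v-stacks, base changed to $\ast=\Spd C$.

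Throughout, $G$ is quasi-split, $B=TN$, and $\mu$ is a dominant cocharacter of $T$, defined over $E$, whose pairings with the roots lie in $\{0,\pm1\}$. Roots are always absolute roots.

A \emph{test space} is a strictly totally disconnected perfectoid space $S=\Spa(R,R^+)$ over $C$. We put $\Lambda_S=R^+/\varpi^k$, and write $X_S$ for the Fargues--Fontaine curve of $S^\flat$ over $\qp$. Let
\[
\cD=(\Spd E/\varphi^\Z)\times\ast ,
\]
where $\varphi$ is the absolute Frobenius. A point $z\in\cD(S)$ gives an untilt $S_z$ of $S^\flat$ over $E$, which is a Cartier divisor in $X_S$. In general $S_z$ differs from $S$. The untilt $S$ only serves to define the coefficients.

A \emph{sheaf} on a stack $Y$ assigns an almost $\Lambda_S$-module to each test space $S\to Y$, compatibly with base change. The unit sheaf is $\one$. We write $R\Gamma_c(Y/S,-)$ for compactly supported cohomology in the formalism of Mann and Hansen--Mann. The facts that we need about it are collected in Appendix~\ref{app}.

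\section{The local Galois side}

In this section we explain how to recover a Galois representation from a sheaf on an open part of $\cD$.

\subsection{Galois representations as sheaves}

Let $F$ be the tilt of the completion of $\overline E$. Then $\widetilde\cD=(\Spd F/\varphi^\Z)\times\ast$ is a $G_E$-torsor over $\cD$. So a smooth $\Lambda[G_E]$-module $M$ defines a sheaf $\und M$ on $\cD$.

Let $j:\cD^\circ\to\cD$ be the complement of finitely many $C$-points. For a sheaf $\cF$ on $\cD^\circ$ put $H^2_c(\cD^\circ,\cF)=H^2(\cD,j_!\cF)$.

\begin{prop}\label{prop:galois}
There is a natural isomorphism $H^2_c(\cD^\circ,\und{M(1)})\cong M_{G_E}$.
\end{prop}

\begin{proof}
We first show that $\Lambda\to R\Gamma(\widetilde\cD,\one)$ is an isomorphism. We may assume $k=1$. The space $U^*=\Spd F\times\ast$ is pro-finite \'etale over a punctured perfectoid open disc, and $\widetilde\cD=U^*/\varphi^\Z$ is proper over $\ast$. Hence $R\Gamma(\widetilde\cD,\one)$ is the cone of $\varphi-1$ on $R\Gamma_c(U^*/\ast,\one)$. By Lemma~\ref{lm:disc}, applied to the ring $\cO_F$ and a pseudo-uniformizer,
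\[
R\Gamma_c(U^*/\ast,\one)=(F/\m_F)\otimes_{\F_p}\Lambda[-1].
\]
The map $\varphi-1$ is bijective on $\m_F$, and it is surjective on $F$ with kernel $\F_p$. So the cone is isomorphic to $\Lambda$. The unit map $\Lambda\to R\Gamma(\widetilde\cD,\one)$ is split by any $C$-point, so it is an isomorphism.

The projection formula and descent along $\widetilde\cD\to\cD$ now give $R\Gamma(\cD,\und{M(1)})=R\Gamma(G_E,M(1))$. The finitely many removed points have cohomology only in degree $0$. By excision (Lemma~\ref{lm:excision}),
\[
H^2_c(\cD^\circ,\und{M(1)})=H^2(G_E,M(1)).
\]
This is $M_{G_E}$ by Tate duality, as $M$ is a union of finite $\Z[G_E]$-modules.
\end{proof}

For a finite Galois extension $E'/E$ with group $\Gamma$, put
\[
V_{E'}(\cF)=H^2_c\bigl(\cD^\circ,\cF\otimes\und{\Lambda[\Gamma](1)}\bigr).
\]
Right translation makes this a $\Gamma$-module, and Proposition~\ref{prop:galois} gives
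\begin{equation}\label{eq:VM}
V_{E'}(\und M)\cong M_{G_{E'}} .
\end{equation}

\subsection{Cancelling multiplicity spaces}

The multiplicity spaces that will arise are not known to be finitely generated. The following lemma removes them.

\begin{lm}\label{lm:cancel}
Let $A$ be $\F$ or $\cO$, and let $\rho$, $\rho'$ be representations of $G_E$ on finite free $A$-modules. Below, $W$ and $W'$ denote $A$-modules with trivial action.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $A=\F$ and that $\rho\otimes W\cong\rho'\otimes W'$ with $W\ne0$. Then $\rho$ is a direct summand of a finite sum of copies of $\rho'$.
\item Suppose that $A=\cO$ and that there is a $c\ge0$ with the following property. For every $s$ there are $W$, $W'$ with $\varpi^sW\ne0$ such that multiplication by $\varpi^c$ on $\rho\otimes W$ factors equivariantly through $\rho'\otimes W'$. Then $\rho[1/p]$ is a direct summand of a finite sum of copies of $\rho'[1/p]$.
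\end{enumerate}
\end{lm}

\begin{proof}
We prove (ii). For (i), omit all powers of $\varpi$.

Let $Q=\Hom_A(\rho,\rho')$. Its invariants are the kernel of a map $(g_i-1)_i:Q\to Q^r$, for finitely many $g_i\in G_E$. Putting this map in Smith normal form, we find $e$ such that
\[
\varpi^e(Q\otimes Z)^{G_E}\subseteq Q^{G_E}\otimes Z
\]
for every $A$-module $Z$. Choose $e$ so that this also holds for $\Hom_A(\rho',\rho)$.

Let $J\subseteq\End_A(\rho)$ be the span of all composites of equivariant maps $\rho\to\rho'\to\rho$. We must show that $1\in J[1/p]$. If not, there is a linear form $\lambda:\End_A(\rho)\to A$ with $\lambda(J)=0$ and $\lambda(1)\ne0$. Take a factorization $\varpi^c=b\circ a$ as in the statement. Applying the above to $Z=\Hom(W,W')$ and $Z=\Hom(W',W)$, we see that $\varpi^{c+2e}=(\varpi^eb)\circ(\varpi^ea)$ lies in the image of $J\otimes\End(W)$ in $\End_A(\rho)\otimes\End(W)$. Applying $\lambda\otimes1$ gives $\varpi^{c+2e}\lambda(1)W=0$. This is false for large $s$.
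\end{proof}

\section{The local automorphic side}

In this section we define the functors $W$ and $\V_{E'}$. We then prove the geometric statement behind Theorem~\ref{ithm:D}.

\subsection{Whittaker characters}

We use the following facts from \cite[\S II.2]{FS}. The v-sheaf $\D$ of sections of $\cO(1)$ is the perfectoid open disc $1+\cO^{\flat\circ\circ}$, via $u\mapsto\log[u]$. The sections of $\cO$ form the sheaf $\und{\qp}$. Both bundles have vanishing $H^1$ over a test space. The map $u\mapsto u^\sharp$ is a homomorphism $\D(S)\to\Lambda_S^\times$. Hence a family of $\cO(1)$-torsors on the curve, parametrized by a stack $Y$, defines an invertible sheaf on $Y$.

For a $T$-bundle $\cT$ on $X_S$, let $\Bun_N^\cT\to S$ be the stack of $B$-bundles together with an identification of the induced $T$-bundle with $\cT$. It maps to $\Bun_G$. Let $\fa=N/[N,N]$. This is a representation of $T$ in which each simple root occurs once, and it defines a vector bundle $\fa_\cT$. A point of $\Bun_N^\cT$ gives an $\fa_\cT$-torsor. So a map of vector bundles
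\[
\psi:\fa_\cT\to\cO(1)
\]
gives, by pushout, an invertible sheaf $\cL_\psi$ on $\Bun_N^\cT$. A trivialization of $\cT$ identifies $\Bun_N^\cT$ with $[S/N(\qp)]$, and $\cL_\psi$ with a smooth character $N(\qp)\to\Lambda_S^\times$.

\begin{df}
We say that $\psi$ is \emph{regular} at $z\in\cD(S)$ if, at every geometric point of $S_z$, it is non-zero on each of the weight lines of $\fa_\cT$.
\end{df}

For $z\in\cD(S)$, let $B^+=B^+_{\mathrm{dR}}(S_z)$ be the completion of $X_S$ along $S_z$, and let $\xi\in B^+$ be an equation of $S_z$. The ring $B^+$ is an $E$-algebra. Let $\cT(\pm z)$ be the modification of $\cT$ along $S_z$ by $\mu(\xi)^{\mp1}$. As $\mu$ is dominant,
\[
\fa_{\cT(-z)}\subseteq\fa_\cT\subseteq\fa_{\cT(z)} .
\]
We keep the letter $\psi$ for its restrictions along such inclusions.

Let $\cT_0$ be the trivial $T$-bundle. Then $\cT_0(z)$ is the pushout of the line bundle $\cO(z)$ on $X_S\otimes_{\qp}E$ along the map $\Res_{E/\qp}\mathbb G_m\to T$ defined by $\mu$. This line bundle has degree one, so over a test space its isomorphism class is independent of $z$. Therefore $\cT_0(y-x)$ is trivial for all $x,y\in\cD(S)$.

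\begin{lm}\label{lm:psi}
Let $y\in\cD(C)$. There is a map $\psi:\fa_{\cT_0(y)}\to\cO(1)$ on $X_C$ that is regular at $y$, and regular outside a finite set of closed points.
\end{lm}

\begin{proof}
The ring $A=\End_T(\fa)$ is a product of finite extensions of $\qp$, and $\fa$ is free of rank one over it. The maps $\psi$ are therefore the sections of a line bundle on $X_C\otimes_{\qp}A$. Regularity at a point means that the section does not vanish at any point above it.

As $\langle\alpha,\mu\rangle\le1$ for all roots $\alpha$, we have $\fa_{\cT_0(y)}\subseteq\fa\otimes\cO(y)\cong\fa\otimes\cO(1)$. So the line bundle has degree $d\ge0$ on each component. Each component is a Fargues--Fontaine curve, on which a line bundle of degree $d$ is isomorphic to $\cO(dw)$ for any closed point $w$. Choose $w$ not above $y$ and take the tautological section.
\end{proof}

\emph{From now on we fix such a pair $(y,\psi)$.} Let $\cD^\circ\subseteq\cD$ be the complement of the finitely many $C$-points whose image in $X_C$ is either the image of $y$ or a point where $\psi$ is not regular. For $x\in\cD^\circ(S)$ we then have:
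\begin{equation}\label{eq:regular}
\text{$\psi$ is regular at $x$ on $\cT_0$, and regular at $y$ on $\cT_0(y-x)$.}
\end{equation}
Indeed, $\cT_0$ agrees with $\cT_0(y)$ near $S_x$, and $\cT_0(y-x)$ agrees with $\cT_0(y)$ near $S_y$.

\subsection{The functors}

Write $N(\qp)$ as an increasing union of compact open subgroups $N_m$. For a smooth $\cO_k[G(\qp)]$-module $\pi$ and a smooth character $\chi:N(\qp)\to\Lambda_S^\times$, put
\[
W^i_\chi(\pi)=\ilim_mH^i(N_m,\pi\otimes_{\cO_k}\chi),
\]
where the transition maps are corestrictions. These functors commute with filtered colimits. As $\Lambda_S$ is flat over $\cO_k$, the functor $W_\chi=W^0_\chi$ is left exact.

\begin{df}\label{df:functors}\
\begin{enumerate}[label=(\roman*)]
\item Let $\chi_0:N(\qp)\to\Lambda^\times$ be the character given by $\cL_\psi$ on $\Bun_N^{\cT_0}$. Put $W(\pi)=W_{\chi_0}(\pi)$.
\item For $x\in\cD^\circ(S)$, the stack $\Bun_N^{\cT_0(y-x)}$ maps to the locus $[\ast/G(\qp)]$ of trivial $G$-bundles. So $\pi$ defines a sheaf $\und\pi$ on it. Put
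\[
\cW(\pi)(S,x)=H^0_c\bigl(\Bun_N^{\cT_0(y-x)}/S,\ \und\pi\otimes\cL_\psi\bigr).
\]
\item Put $\V_{E'}(\pi)=V_{E'}(\cW(\pi))$.
\end{enumerate}
\end{df}

By Lemma~\ref{lm:quotient}, a trivialization of $\cT_0(y-x)$ identifies $\cW(\pi)(S,x)$ with $W_{\chi_x}(\pi)$, where $\chi_x$ is the character given by $\cL_\psi$. A change of trivialization acts through $T(\qp)$. It follows that $\cW(\pi)$ is a sheaf on $\cD^\circ$, as (iii) requires. It also follows that $\cW$ is an $\cO_k$-linear left exact functor of the restriction of $\pi$ to $B(\qp)$.

\subsection{Non-degenerate representations}

Choose $t\in T(\qp)$ and a compact open subgroup $N_0$ such that the groups $N_m=t^{-m}N_0t^m$, for $m\in\Z$, increase with $m$, have union $N(\qp)$, and have trivial intersection. On $N_0$-invariant vectors put
\[
U_tv=\sum_{n\in N_0/N_{-1}}ntv .
\]

\begin{df}\label{df:ordinary}
A smooth representation $\pi$ of $G(\qp)$ over $\F$ is \emph{ordinary} if $U_t$ has an eigenvalue in $\F^\times$ on $\pi^{N_0}$. It is \emph{non-degenerate} if $W(\pi)\ne0$.

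Let $\Pi$ be a unitary Banach representation over $L$ with unit ball $\Pi^\circ$. It is \emph{ordinary} if $U_t$ has an eigenvalue in $\cO^\times$ on $\Pi^{N_0}$. It is \emph{non-degenerate} if no fixed power of $\varpi$ kills $W(\Pi^\circ/\varpi^k)$ for all $k$.
\end{df}

\begin{prop}\label{prop:ordinary}
Ordinary representations are non-degenerate.
\end{prop}

\begin{proof}
In both cases it suffices to treat a smooth $\cO_k$-representation $\pi$ with a vector $v\in\pi^{N_0}$ such that $\varpi^{k-1}v\ne0$ and $U_tv=av$ for a unit $a$. We show that $W(\pi)$ contains $\Lambda$.

Since $U_tv=av$, the rule $1_{nN_m}\mapsto a^mnt^{-m}v$ is compatible with the subdivision of cosets. It defines an $N(\qp)$-equivariant map
\[
C_c^\infty(N(\qp),\cO_k)\to\pi .
\]
If the kernel were non-zero, it would meet some $C^\infty(N_m,\cO_k)$. As $N_m$ is a pro-$p$ group, it would then contain $\varpi^{k-1}1_{N_m}$, whose image is non-zero. So the map is injective.

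Multiplication by $\chi_0^{\pm1}$ identifies $C_c^\infty(N(\qp),\cO_k)\otimes\chi_0$ with $C_c^\infty(N(\qp),\Lambda)$. The $N_m$-invariants of the latter are $\Lambda[N_m\backslash N(\qp)]$, and corestriction is the natural projection. The colimit is $\Lambda$. We conclude by left exactness.
\end{proof}

The next result gives examples that need not be ordinary. It applies to both maximal parabolic subgroups of $\GSp_4$.

\begin{prop}\label{prop:supersingular}
Let $P\supseteq B$ be a parabolic subgroup whose Levi factor $M$ is the product of ${\GL_2}_{/\qp}$ and a torus. Let $\tau$ be the tensor product of an absolutely irreducible supersingular representation of $\GL_2(\qp)$ over $\F$ and a character. If $\pi$ contains the representation $\Ind_{\overline P(\qp)}^{G(\qp)}\tau$ induced from the opposite parabolic, then $\pi$ is non-degenerate.
\end{prop}

\begin{proof}
Let $N_M=(N\cap M)(\qp)\cong\qp$. The ring $A=\plim_j\F[\qp/p^j\Z_p]$ is a rank one valuation ring. Let $\Phi$ be its fraction field, so that $\Phi/A\cong C_c^\infty(N_M,\F)$. By \cite[\S II.2]{Col}, $\tau|_{N_M}$ contains the module $\widetilde D/\widetilde D^+$, the quotient of a non-zero $\Phi$-vector space by a bounded open $A$-submodule. So it contains $\Phi/J$ for some non-zero fractional ideal $J$.

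Write $J$ as an increasing union of principal ideals. Then $\Phi/J$ is a colimit of copies of $\Phi/A$, along multiplication by elements $b_i\in A$ whose valuations have finite sum.

The functions supported on the open cell form the compact induction of $\tau$ from $N_M$ to $N(\qp)$. By the computation in the previous proof, $W(\pi)$ therefore contains a colimit of copies of $\Lambda$ along the images of the $b_i$. Now $\chi_0|_{N_M}$ is the reduction of $a\mapsto\eta^a$ for some $\eta\in\D(C)$, and $\eta\ne1$ by Lemma~\ref{lm:psi}. The resulting map $A\to\cO_{C^\flat}$ multiplies valuations by a finite constant. So the colimit is not almost zero.
\end{proof}

\subsection{A character sum on the affine line}

Let $z\in\cD(S)$. After trivializing its last term, the sequence
\begin{equation}\label{eq:ext}
0\to\cO(1)\to\cO(1)(S_z)\to\cO_{S_z}\to0
\end{equation}
defines a family of $\cO(1)$-torsors parametrized by $\A^1_{S_z}$. Let $\cL_z$ be the associated invertible sheaf. It plays the role of the Artin--Schreier sheaf.

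\begin{lm}\label{lm:line}
We have $R\Gamma_c(\A^1_{S_z}/S,\cL_z)=0$.
\end{lm}

\begin{proof}
We may assume $k=1$, so that $\Lambda_S$ is a quotient of $R^{\flat+}$. Let $\epsilon\in\D(S)$ be a section of $\cO(1)$ with divisor $S_z$. Then $\A^1_{S_z}=\D_S/\epsilon^{\qp}$. Choose $\eta\in\D(S)$ whose image in $\A^1(S_z)$ is a unit. The sequence \eqref{eq:ext} is the pushout of
\[
0\to\cO\to\cO(S_z)\to\cO_{S_z}\to0
\]
along the section $\eta$. So, after possibly inverting $\eta$, the sheaf $\cL_z$ is given by the character $\chi:a\mapsto\eta^{-a}$ of the covering group $\qp$.

Apply Lemma~\ref{lm:disc} to the ring $\F_p[u^{1/p^\infty}]$ and the element $u-1$. It gives
\[
R\Gamma_c(\D_S/S,\one)=\bigcup_jV_j[-1],\qquad
V_j=\Lambda_S[w,(w-1)^{-1}]/\Lambda_S[w],\quad w=u^{1/p^j}.
\]
An element $a\in\qp$ acts by the operator $[a]$ that substitutes $\epsilon^{a/p^j}w$ for $w$. By Lemma~\ref{lm:quotient}, it suffices to show for each $j$ that
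\begin{equation}\label{eq:colim}
\ilim_mH^*(p^{-m}\Z_p,V_j\otimes\chi)
\end{equation}
is almost zero. This can be checked at rank one points. So assume that $R^\flat$ is a field with valuation $v$.

Put $\epsilon_j=\epsilon^{1/p^j}$ and $Z=\epsilon_j^{\Z_p}$. Expansion at $w=\infty$ embeds $V_j$ equivariantly in $\prod_{i>0}\Lambda_Sw^{-i}$. On each factor, $[a]$ acts by $\zeta^a$ for some $\zeta\in Z$. Since $Z$ is compact and $\eta\notin Z$, the number $c=\max_{\zeta\in Z}v(\eta-\zeta)$ is finite. Consider
\[
g_n(Y)=\prod_{b=0}^{p^n-1}(Y-\epsilon_j^b).
\]
For $\zeta\in Z$ and $0\le i<n$, there are $p^{n-i}-p^{n-i-1}$ values of $b$ with $v(\zeta-\epsilon_j^b)=p^iv(\epsilon_j-1)$. Hence
\[
v(g_n(\zeta))\ge n(p-1)p^{n-1}v(\epsilon_j-1),\qquad v(g_n(\eta))\le p^nc .
\]
Fix $s$, and put $h=g_n^{1/p^{n+s}}\in R^{\flat+}[Y^{1/p^\infty}]$. We let $Y^a$ act as $[a]$. For $n$ large, $h(\zeta)$ vanishes in $\Lambda_S$ for all $\zeta\in Z$, so $h$ kills $V_j$.

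On the other hand, a group acts trivially on its own cohomology. So for $m\ge n+s$, the operator $h$ acts on $H^*(p^{-m}\Z_p,V_j\otimes\chi)$ as the scalar $h(\eta)$. This scalar has valuation at most $c/p^s$. As $s$ is arbitrary, \eqref{eq:colim} is almost zero.
\end{proof}

\subsection{Hecke modifications}

Let $z\in\cD(S)$, and let $\cT$ be a $T$-bundle on $X_S$ that admits a trivialization. Let $\cY(\cT,z)$ be the stack of pairs $(\cE,\cE')$, where $\cE\in\Bun_N^\cT$ and $\cE'$ is a modification of type $\mu$, along $S_z$, of the $G$-bundle induced by $\cE$. We map it to $\Bun_G$ by $\cE'$, and pull back $\cL_\psi$ to it by $\cE$. A trivialization of $\cT$ gives
\[
\cY(\cT,z)=[\Gr_z/N(\qp)],\qquad \Gr_z=G(B^+)\mu(\xi)G(B^+)/G(B^+).
\]
As $\mu$ is minuscule, $\Gr_z$ is a flag variety over $S_z$.

Let $\cI\to\Bun_G$ be any map of stacks such that $\Gr_z\times_{\Bun_G}\cI\to S$ is separated and bdcs (see \S\ref{app:formalism}). A subscript $\cI$ denotes base change from $\Bun_G$ to $\cI$.

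\begin{prop}\label{prop:cell}
There is a canonical open immersion $\Bun_N^{\cT(-z)}\to\cY(\cT,z)$ over $\Bun_G$, compatible with the sheaves $\cL_\psi$. If $\psi:\fa_\cT\to\cO(1)$ is regular at $z$, it induces an isomorphism
\[
R\Gamma_c\bigl((\Bun_N^{\cT(-z)})_\cI/S,\cL_\psi\bigr)\xrightarrow{\ \sim\ }R\Gamma_c\bigl(\cY(\cT,z)_\cI/S,\cL_\psi\bigr).
\]
\end{prop}

\begin{proof}
The group $G$ splits over $B^+$, since $S_z$ is strictly totally disconnected. The Bruhat cells of $\Gr_z$ are the $N(B^+)$-orbits of the points $\nu(\xi)$, for $\nu$ in the Weyl orbit of $\mu$. They give a finite stratification of $\cY(\cT,z)$ by substacks $\cY_\nu$. The open stratum is $\cY_\mu$, and it does not depend on any choice.

Let $\cT_\nu$ be the modification of $\cT$ by $\nu(\xi)$. By Beauville--Laszlo gluing, $\cY_\nu$ classifies the following data: a bundle $\cE\in\Bun_N^\cT$, a bundle $\cE'\in\Bun_N^{\cT_\nu}$, and an isomorphism between them away from $S_z$. The isomorphism must induce the given one on $T$-bundles and have relative position in $N(B^+)\nu(\xi)N(B^+)$. In particular, the map from $\cY_\nu$ to $\Bun_G$ factors through
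\[
f_\nu:\cY_\nu\to\Bun_N^{\cT_\nu},\qquad(\cE,\cE')\mapsto\cE'.
\]
Take a point $\cE'$ over a test space, and trivialize it over $B^+$. The fibre of $f_\nu$ is then $N(B^+)\nu(\xi)^{-1}N(B^+)/N(B^+)$. This is an affine space over the untilt given by $z$. Its coordinates $c=(c_\beta)$ are indexed by the positive roots with $\langle\beta,\nu\rangle=-1$, and $c$ corresponds to the coset of $\prod_\beta u_\beta(c_\beta)\,\nu(\xi)^{-1}$. Here $u_\beta$ parametrizes the root group of $\beta$.

For $\nu=\mu$ there are no such roots, so $f_\mu$ is an isomorphism onto $\Bun_N^{\cT(-z)}$. In this case the $\fa_\cT$-torsor of $\cE$ is the pushout of the $\fa_{\cT(-z)}$-torsor of $\cE'$. This proves the first assertion.

Now let $\nu\ne\mu$. We claim that $f_{\nu!}\cL_\psi=0$. In the fibre above, the bundle $\cE_c$ is obtained from $\cE_0$ by regluing along $S_z$ with
\[
\nu(\xi)\prod_\beta u_\beta(c_\beta)\,\nu(\xi)^{-1}=\prod_\beta u_\beta(\xi^{-1}c_\beta).
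\]
The associated $\cO(1)$-torsor is therefore reglued with $\xi^{-1}\ell(c)$, where
\[
\ell(c)=\sum_{\alpha\text{ simple},\ \langle\alpha,\nu\rangle=-1}c_\alpha\,\psi(e_\alpha)|_{S_z}
\]
and $e_\alpha$ is the basis vector of $\fa$ given by $u_\alpha$. So, on the fibre, $\cL_\psi$ is the tensor product of $(\pm\ell)^*\cL_z$ and a sheaf pulled back from the base. As $\nu$ is not dominant, the sum defining $\ell$ is not empty. As $\psi$ is regular at $z$, its coefficients are units. We may thus take $\pm\ell$ as one of the coordinates. The claim follows from Lemma~\ref{lm:line} and base change.

Let $f:\cZ\to\cZ'$ be the base change of $f_\nu$ to $\cI$. Then $f_!\cL_\psi=0$. The object $\cM=f_!\one$ is invertible, by Lemma~\ref{lm:comparison} for affine spaces. Consider
\[
R\Gamma_c\bigl(\cZ\times_{\cZ'}\cZ/S,\ \mathrm{pr}_1^*\cL_\psi\otimes\cM^{-1}\bigr).
\]
Pushing forward along $\mathrm{pr}_1$ shows that this is $R\Gamma_c(\cZ/S,\cL_\psi)$. Pushing forward along $\mathrm{pr}_2$ shows that it is $R\Gamma_c(\cZ/S,f^*(f_!\cL_\psi\otimes\cM^{-1}))=0$. So the strata with $\nu\ne\mu$ have no compactly supported cohomology, and we conclude by excision.
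\end{proof}

\section{Local-global compatibility}

In this section we prove the theorems of the introduction.

\subsection{The setup}

Fix a global setting as in \S\ref{sec:intro}, and let $\Sh_{K^p}=\plim_{K_p}\Sh_{K^pK_p,E}^\lozenge$. Let $\Gr\to\Spd E$ be the Schubert variety of type $\mu$, whose fibres are the $\Gr_z$. We need the following theorem of Kim \cite[Theorem~D]{Kim}. It extends the constructions of \cite{Zhang} and \cite{DHKZ} from the good reduction locus to the whole Shimura variety.

\begin{thm}\label{thm:igusa}
There is a v-stack $\Igs$ over $\Bun_G$, with an action of $\mathsf G(\A_f^p)$, such that the Hodge--Tate period map induces an isomorphism
\[
\Sh_{K^p}\cong\Gr\times_{\Bun_G}[\Igs/K^p].
\]
It is compatible with $G(\qp)$ and with the Hecke action away from $p$. The absolute Frobenius of $\Igs$ acts trivially on the fibre product.
\end{thm}

We put $\cI=[\Igs/K^p]$. By the last assertion, the isomorphism descends from $\Spd E$ to $\Spd E/\varphi^\Z$. So for $z\in\cD(S)$ we have
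\begin{equation}\label{eq:fibre}
(\Gr_z)_\cI\cong\Sh_{K^p,S_z},
\end{equation}
naturally in $(S,z)$. This space is pro-finite \'etale over a variety over $S_z$, so Proposition~\ref{prop:cell} applies to $\cI$. The algebra $\T$ acts on $\cI$ by finite \'etale correspondences over $\Bun_G$. It therefore acts on the cohomology of both sides in Proposition~\ref{prop:cell}, and the isomorphism is equivariant.

Each $\Ht^j_c(\cO_k)$ is an admissible smooth representation of $G(\qp)$ \cite{EmInt}, and a union of finite $\T[G_E]$-modules. By d\'evissage, $\Ht^j_c(\cO_k)_\m=0$ for $j<q$.

\subsection{Exchanging the two Galois actions}

\begin{thm}\label{thm:exchange}
Let $I\subseteq\T$ be an ideal and put $H=\Ht^q_c(\cO_k)_\m[I]$. There is an isomorphism of sheaves on $\cD^\circ$
\[
\cW(H)\cong\und{W(H)},
\]
where $G_E$ acts on $W(H)$ through its action on $H$. Consequently, $\V_{E'}(H)\cong W(H)_{G_{E'}}$ as $\Gal(E'/E)$-modules.
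\end{thm}

\begin{proof}
Suppose first that $I=0$. Let $x\in\cD^\circ(S)$, and consider the two stacks
\[
\cY_1=\cY(\cT_0(y-x),y)_\cI,\qquad\cY_2=\cY(\cT_0,x)_\cI .
\]
By \eqref{eq:regular}, Proposition~\ref{prop:cell} applies to both. The open substack is $(\Bun_N^{\cT_0(-x)})_\cI$ in both cases. So is the sheaf on it, since it is attached to the restriction of our fixed $\psi$ to $\fa_{\cT_0(-x)}\subseteq\fa_{\cT_0(y)}$. We obtain a $\T$-equivariant isomorphism
\begin{equation}\label{eq:swap}
R\Gamma_c(\cY_1/S,\cL_\psi)\cong R\Gamma_c(\cY_2/S,\cL_\psi),
\end{equation}
which is natural in $(S,x)$. We compute both sides by first integrating over the Shimura variety.

By \eqref{eq:fibre}, the map $\cY_1\to\Bun_N^{\cT_0(y-x)}$ is the pullback of
\[
[\Sh_{K^p,y}/G(\qp)]\to[\ast/G(\qp)],
\]
where $\Sh_{K^p,y}$ is the Shimura variety over the fixed untilt $y$. Fix a lift of $y$ to $\widetilde\cD$. By Lemma~\ref{lm:comparison}, the compactly supported cohomology sheaves of this map are the sheaves attached to the representations $\Ht^j_c(\cO_k)$ of $G(\qp)$. We get a $\T$-equivariant spectral sequence
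\[
H^i_c\bigl(\Bun_N^{\cT_0(y-x)}/S,\ \und{\Ht^j_c(\cO_k)}\otimes\cL_\psi\bigr)\ \Rightarrow\ H^{i+j}_c(\cY_1/S,\cL_\psi).
\]
By Lemma~\ref{lm:quotient}, its terms are $W^i_{\chi_x}(\Ht^j_c(\cO_k))$. They vanish for $i<0$, and their localizations at $\m$ vanish for $j<q$. Hence
\[
H^q_c(\cY_1/S,\cL_\psi)_\m=\cW(H)(S,x).
\]

Next, $\cY_2=[\Sh_{K^p,S_x}/N(\qp)]$, and $\cL_\psi$ is given on it by the fixed character $\chi_0$. By Lemma~\ref{lm:comparison}, $H^j_c(\Sh_{K^p,S_x}/S,\one)$ is the value at $(S,x)$ of the sheaf on $\cD$ attached to the Galois module $\Ht^j_c(\cO_k)\otimes\Lambda$. The same spectral sequence argument gives
\[
H^q_c(\cY_2/S,\cL_\psi)_\m=\und{W(H)}(S,x).
\]
All these identifications are natural in $(S,x)$. So \eqref{eq:swap} gives a $\T$-equivariant isomorphism of sheaves, which settles the case $I=0$.

In general, the admissible representation $\Ht^q_c(\cO_k)_\m$ is Artinian. So $H$ is the common kernel of finitely many elements of $I$. As $\cW$ and $W$ are left exact, the first assertion follows. The second follows from \eqref{eq:VM}.
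\end{proof}

\subsection{Recovering the Galois representation}

By Proposition~\ref{prop:ordinary}, the next two results imply Theorems~\ref{ithm:A} and \ref{ithm:B}. In their proofs we turn almost modules into modules by the exact faithful functor $\m_C\otimes_{\cO_C}-$.

\begin{thm}\label{thm:modp}
Consider two global settings with the same local datum, satisfying \eqref{eq:typic} with $(\rhobar,\pi)$ and $(\rhobar',\pi')$. Suppose that $\pi$ is non-degenerate and that $\pi\cong\pi'$ as representations of $B(\qp)$. Then $\rhobar$ and $\rhobar'$ have the same indecomposable summands, up to multiplicity. If moreover $\dim\rhobar=\dim\rhobar'$ and $\rhobar$ has no repeated summand, then $\rhobar\cong\rhobar'$.
\end{thm}

\begin{proof}
Let $n=\dim\rhobar$ and $n'=\dim\rhobar'$. Choose $E'$ such that $G_{E'}$ acts trivially on both representations. Theorem~\ref{thm:exchange}, with $k=1$ and $I$ the maximal ideal, gives
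\[
\V_{E'}(\pi)^{\oplus n}\cong\rhobar\otimes W(\pi),\qquad
\V_{E'}(\pi')^{\oplus n'}\cong\rhobar'\otimes W(\pi').
\]
As $\V_{E'}(\pi)\cong\V_{E'}(\pi')$, we get $\rhobar\otimes W(\pi)^{\oplus n'}\cong\rhobar'\otimes W(\pi')^{\oplus n}$. Both multiplicity spaces are non-zero. The first assertion follows from Lemma~\ref{lm:cancel}(i), applied in both directions, and the Krull--Schmidt theorem. If $\rhobar$ has no repeated summand, it is then a direct summand of $\rhobar'$. This gives the second assertion.
\end{proof}

\begin{thm}\label{thm:padic}
Consider two global settings with the same local datum, and ideals $\p$, $\p'$ satisfying \eqref{eq:typic0} with $(\rho,\Pi)$ and $(\rho',\Pi')$. Suppose that $\Pi$ is non-degenerate and that $\Pi\cong\Pi'$ as Banach representations of $B(\qp)$. Then the conclusions of Theorem~\ref{thm:modp} hold for $\rho$ and $\rho'$.
\end{thm}

\begin{proof}
For two families of modules indexed by $k$, write $A_k\sim A'_k$ if there are equivariant maps in both directions whose composites are $\varpi^c$, with $c$ independent of $k$. This relation is transitive, and it is preserved by $\cO$-linear functors.

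Put $H_k=\Ht^q_c(\cO_k)[\p]=\Ht^q_c(\cO_k)_\m[\p]$. The vanishing in degree $q-1$ shows that $H_k=H_\infty[\varpi^k]$, where $H_\infty=\ilim_kH_k$. The Pontryagin dual of $H_\infty$ is finitely generated over the noetherian ring $\cO[[K_p]]$, because $H_1$ is admissible. Its $\varpi$-power torsion therefore has bounded exponent. Hence $(\plim_jH_j)/\varpi^k\to H_k$ is injective, with cokernel killed by a fixed power of $\varpi$. Now $\plim_jH_j$ is a bounded open lattice in $\rho\otimes\Pi$. For a stable lattice $\rho^\circ\subseteq\rho$ and $\pi_k=\Pi^\circ/\varpi^k$, we deduce that
\[
H_k\sim\rho^\circ\otimes\pi_k
\]
as $G_E\times G(\qp)$-modules. The same holds in the second setting, and $\pi_k\sim\pi'_k$ as $B(\qp)$-modules.

Choose $E_k/E$ such that $G_{E_k}$ acts trivially on $\rho^\circ/\varpi^k$ and on $\rho'^\circ/\varpi^k$. With $n=\dim\rho$, Theorem~\ref{thm:exchange} gives
\[
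\V_{E_k}(\pi_k)^{\oplus n}\sim\V_{E_k}(H_k)\cong W(H_k)_{G_{E_k}}\sim\rho^\circ\otimes W(\pi_k).
\]
Comparing with the second setting, where $n'=\dim\rho'$, we get
\[
\rho^\circ\otimes W(\pi_k)^{\oplus n'}\sim\rho'^\circ\otimes W(\pi_k)^{\oplus n}.
\]
The exponent of $W(\pi_k)$ is unbounded. We conclude as before, using Lemma~\ref{lm:cancel}(ii).
\end{proof}

\subsection{Siegel threefolds}\label{sec:siegel}

Let $\mathsf G=\GSp_4$ over $\Q$, so that $E=\qp$. Let $\T$ be the spherical Hecke algebra away from a finite set of primes. We say that an ideal of $\T$ is attached to a representation of $G_\Q$ if the Hecke polynomials reduce, modulo the ideal, to the characteristic polynomials of Frobenius elements. We use the normalization in which these representations occur in $H^3$.

Suppose that $\m$ is attached to an absolutely irreducible $\rbar:G_\Q\to\GSp_4(\F)$, and that
\begin{equation}\label{eq:conc}
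H^i_c(\Sh_{K^pK_p,\overline\Q},\F)_\m=0\quad\text{for all $i\ne3$ and all $K_p$.}
\end{equation}
Define $\pi(\rbar)$ as in Theorem~\ref{ithm:C}. If $\p$ is attached to a lift $r:G_\Q\to\GSp_4(\cO)$, put $\Pi(r)=\Hom_{G_\Q}(r,\Ht^3_c(L)[\p])$.

\begin{thm}\label{thm:siegel}
Let $\rbar$ and $\rbar'$ be as above, possibly for different tame levels.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\pi(\rbar)$ is non-degenerate and $\pi(\rbar)\cong\pi(\rbar')$, then $\rbar|_{G_{\qp}}\cong\rbar'|_{G_{\qp}}$.
\item Let $r$, $r'$ be lifts. If $\Pi(r)$ is non-degenerate and $\Pi(r)\cong\Pi(r')$, then $r[1/p]|_{G_{\qp}}\cong r'[1/p]|_{G_{\qp}}$.
\end{enumerate}
The isomorphisms are of four-dimensional representations, and the local similitude characters agree.
\end{thm}

\begin{proof}
We first check \eqref{eq:typic} and \eqref{eq:typic0}, following \cite[\S5]{SchLT}. Let $K=K^pK_p$. By \eqref{eq:conc}, the module $M_K=H^3_c(\Sh_{K,\overline\Q},\cO)_\m$ is torsion-free, and $\Ht^3_c(\cO_k)_\m$ is the union of the $M_K/\varpi^k$. As $\rbar$ is irreducible, only cuspidal representations of general type contribute to $M_K$. So $M_K\otimes\overline\Q_p$ is a direct sum of the four-dimensional Galois representations attached to its Hecke eigensystems \cite{We}, \cite{GT}.

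Let $\T_K$ be the image of $\T$ in $\End(M_K)$. By \cite{Car}, these representations come from a single $r_K:G_\Q\to\GL_4(\T_K)$, which is determined by its trace. The map $\T_K[G_\Q]\to M_4(\T_K)$ is surjective, and its kernel kills $M_K$. It follows that $\F[G_\Q]$ acts on $\Ht^3_c(\F)[\m]$ through $\End(\rbar)$, and that $\cO[G_\Q]$ acts on $\Ht^3_c(L)[\p]$ through $\End(r)$. By Morita equivalence these spaces are $\rbar\otimes\pi(\rbar)$ and $r\otimes\Pi(r)$.

The centre of $\mathsf G(\A_f)$ acts on cohomology through $\A_f^\times/\Q_{>0}^\times$. On an eigenspace it acts by a character, which is determined by the central Hecke operators. By class field theory this character corresponds to the similitude character, up to a fixed normalization. So the two local Galois representations have the same similitude character $\nu$.

By Theorems~\ref{thm:modp} and \ref{thm:padic}, they also have the same indecomposable summands. To compare multiplicities we may extend scalars to an algebraically closed field. Since the total dimension is $4$, the multiplicities are forced unless the summands are exactly two or three distinct characters. In those cases the symplectic form shows that $\chi$ and $\nu\chi^{-1}$ have the same multiplicity, and that this multiplicity is even if $\chi^2=\nu$. If there are two characters, each therefore occurs twice. If there are three, the repeated one is the unique one with $\chi^2=\nu$.
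\end{proof}

\appendix

\section{Some facts on \texorpdfstring{$\cO^+/p$}{O+/p}-sheaves}\label{app}

\subsection{The formalism}\label{app:formalism}

Mann \cite{Mann} attaches to each stack $Y$ over $\ast$ a symmetric monoidal stable $\infty$-category $D(Y)$ of solid almost $\cO_Y^+/\varpi^k$-modules. These categories satisfy v-hyperdescent.

The discrete objects over a test space $S$ are the complexes of almost $\Lambda_S$-modules. Base change between test spaces is flat \cite[Proposition~7.23]{ECD}. So discrete objects have cohomology sheaves, whose formation commutes with pullback, and our sheaves are the discrete objects in degree $0$. An almost $\Lambda_S$-module is a sheaf on the profinite set $\pi_0(S)$. It thus vanishes if it vanishes at all rank one points. As $\varpi$ is nilpotent in $\Lambda$, isomorphisms can be checked after derived reduction to $k=1$.

A map is \emph{bdcs} if it is locally compactifiable, representable in locally spatial diamonds, and $p$-bounded. Examples are analytic varieties over an untilt of a test space, perfectoid discs, bundles in affine spaces, and pro-finite \'etale covers of these. Hansen and Mann \cite{HM} define a larger class of \emph{$p$-fine} maps. It contains $[Y/H]\to S$ whenever a $p$-adic Lie group $H$ acts on a separated bdcs space $Y\to S$.

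For a $p$-fine map $f$ there is a functor $f_!$ with the following properties \cite{Mann}, \cite{HM}. It preserves colimits, is compatible with composition and base change, and satisfies the projection formula. It is left adjoint to $f^*$ if $f$ is \'etale. It equals $f_*$ if $f$ is proper and bdcs. It also equals $f_*$, which is group cohomology, if $f$ is $[S/H]\to S$ for a profinite group $H$ of finite $p$-cohomological dimension. For $f:Y\to S$ we write $R\Gamma_c(Y/S,-)=f_!$.

\subsection{Four lemmas}

\begin{lm}\label{lm:excision}
Let $i:Z\to Y$ be a closed substack and $j$ its open complement. Then $j_!j^*\to\mathrm{id}\to i_!i^*$ is a fibre sequence.
\end{lm}

\begin{proof}
By the projection formula and base change, it suffices to evaluate on $\one$ when $Y$ is a test space. Then $Z$ is closed and stable under generization, so it is the intersection of its open and closed neighbourhoods $V$. We have $j_!\one=\ilim\one_{Y\setminus V}$ and $i_!\one=\ilim\one_V$.
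\end{proof}

\begin{lm}\label{lm:quotient}
Let $H$ be the group of $\qp$-points of a unipotent group, written as an increasing union of compact open subgroups $H_m$. Suppose that $H$ acts on a separated bdcs space $Y\to S$. For $\cF\in D([Y/H])$,
\[
R\Gamma_c([Y/H]/S,\cF)=\ilim_mR\Gamma\bigl(H_m,R\Gamma_c(Y/S,\cF)\bigr),
\]
where the transition maps are corestrictions.
\end{lm}

\begin{proof}
Pushing forward to $[S/H]$, we may assume $Y=S$. The maps $g_m:[S/H_m]\to[S/H]$ are \'etale. We have $\ilim g_{m!}g_m^*=\mathrm{id}$, because $\ilim\Z[H/H_m]=\Z$. Each $H_m$ is a torsion-free compact $p$-adic Lie group, so compactly supported cohomology of $[S/H_m]$ is group cohomology. The transition maps are the traces along the finite \'etale maps $[S/H_m]\to[S/H_{m+1}]$.
\end{proof}

\begin{lm}\label{lm:comparison}
Let $Z$ be a separated scheme of finite type over $E$, and let $z\in\cD(S)$. Then $R\Gamma_c(Z_{S_z}/S,\one)$ is discrete. Its $j$-th cohomology is naturally the value at $(S,z)$ of the sheaf attached to the Galois module $H^j_c(Z_{\overline E},\cO_k)\otimes\Lambda$. The same holds for the limit of a tower of finite \'etale covers of $Z$, with the colimit of the cohomology groups.
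\end{lm}

\begin{proof}
By compactification and excision we may assume that $Z$ is proper. Lift $z$ to $\Spd F$. There is a natural map
\[
R\Gamma(Z_{\overline E},\Z_p)\otimes^{\mathrm L}\Lambda_S\to R\Gamma(Z_{S_z},\one),
\]
compatible with changes of the lift. It suffices to check that it is an isomorphism modulo one pseudo-uniformizer. Choose $\varpi'\in\m_F$ of such small valuation that its untilts divide $\varpi$ on $S$ and $p$ on $S_z$. Modulo $\varpi'$ the coefficient sheaf is $\cO^{\flat+}/\varpi'$, which does not depend on the untilt. The map is then a base change of the primitive comparison isomorphism \cite[Theorem~3.17]{Survey}.

For a tower, the map from the limit to $Z_{S_z}$ is proper, and the pushforward of $\one$ is the colimit of the pushforwards from finite levels.
\end{proof}

\begin{lm}\label{lm:disc}
Let $k=1$. Let $A$ be a perfect $\F_p$-algebra and $\theta\in A$. Let $Y$ be the affinoid perfectoid space over $S^\flat$ defined by the completion of $A\otimes_{\F_p}R^{\flat+}$. Let $U\subseteq Y$ be the locus where $\theta$ is topologically nilpotent, and $U^*\subseteq U$ the locus where it is also invertible. If $U$, respectively $U^*$, is bdcs and partially proper over $S$, then
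\begin{align*}
R\Gamma_c(U/S,\one)&=\bigl[A\to A[1/\theta]\bigr]\otimes_{\F_p}\Lambda_S,\\
R\Gamma_c(U^*/S,\one)&=\bigl[(\theta^{1/p^\infty})\to A[1/\theta]\bigr]\otimes_{\F_p}\Lambda_S,
\end{align*}
with the complexes in degrees $0$ and $1$. These identifications respect the $S$-automorphisms of $Y$ that preserve the open set.
\end{lm}

\begin{proof}
Let $j$ be the inclusion of $U$ or $U^*$. This open set is an increasing union of partially proper open sets, each contained in a closed subspace that is proper over $S$. For each of them, compactly supported cohomology is the cohomology on $Y$ of the extension by zero. As $Y$ is qcqs, we may pass to the colimit. So the left-hand sides are $R\Gamma(Y,j_!\one)$.

The spaces $Y$, $Y\setminus U$ and $\{\theta=0\}$ are affinoid perfectoid, and $Y\setminus U$ has the same rank one points as $\{|\theta|=1\}$. They are almost acyclic. Their rings $\cO^+/\varpi$ are almost equal to the tensor products of $\Lambda_S$ with $A$, $A[1/\theta]$ and $A/(\theta^{1/p^\infty})$. Now apply Lemma~\ref{lm:excision}.
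\end{proof}

\begin{thebibliography}{LLMPQ}

\bibitem[AL]{AL} J.~Ansch\"utz and A.-C.~Le Bras, \emph{A Fourier transform for Banach--Colmez spaces}, arXiv:2111.11116.

\bibitem[Br]{Br} C.~Breuil, \emph{Induction parabolique et $(\varphi,\Gamma)$-modules}, Algebra Number Theory \textbf{9} (2015).

\bibitem[B+]{local} C.~Breuil, F.~Herzig, Y.~Hu, K.~Kozio\l, S.~Morra, B.~Schraen and S.~W.~Shin, \emph{To be or not to be local}, arXiv:2606.28818.

\bibitem[BHHMS]{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra and B.~Schraen, \emph{Multivariable $(\varphi,\cO_K^\times)$-modules and local-global compatibility}, arXiv:2211.00438.

\bibitem[Ca]{Car} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. \textbf{165} (1994).

\bibitem[Co]{Col} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\qp)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).

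\bibitem[DHKZ]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[Di]{Ding} Y.~Ding, \emph{$p$-adic Hodge parameters in the crystabelline representations of $\GL_n$}, Publ. Math. IH\'ES (2025).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\GL(2)$}, Amer. J. Math. \textbf{105} (1983).

\bibitem[Em1]{EmInt} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).

\bibitem[Em2]{EmLG} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint (2011).

\bibitem[EL]{EL} J.~Enns and H.~Lee, \emph{Mod $p$ local-global compatibility for $\GSp_4(\qp)$ in the ordinary case}, arXiv:2112.12256.

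\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. \textbf{153} (2001).

\bibitem[GT]{GT} T.~Gee and O.~Ta\"ibi, \emph{Arthur's multiplicity formula for $\GSp_4$ and restriction to $\mathrm{Sp}_4$}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem[HL]{HL} L.~Hamann and S.~Y.~Lee, \emph{Torsion vanishing for some Shimura varieties}, arXiv:2309.08705.

\bibitem[HM]{HM} D.~Hansen and L.~Mann, \emph{$p$-adic sheaves on classifying stacks, and the $p$-adic Jacquet--Langlands correspondence}, arXiv:2207.04073.

\bibitem[HLM]{HLM} F.~Herzig, D.~Le and S.~Morra, \emph{On mod $p$ local-global compatibility for $\GL_3$ in the ordinary case}, Compos. Math. \textbf{153} (2017).

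\bibitem[Ki]{Kim} D.~Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.

\bibitem[La]{Lau} G.~Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. \textbf{54} (1987).

\bibitem[LLMPQ]{LLMPQ} D.~Le, B.~V.~Le Hung, S.~Morra, C.~Park and Z.~Qian, \emph{Moduli of Fontaine--Laffaille representations and a mod-$p$ local-global compatibility result}, arXiv:2109.02720.

\bibitem[LQ]{LQ} K.~Liu and Z.~Qian, \emph{A note on mod-$p$ local-global compatibility via Scholze's functor}, preprint.

\bibitem[Ma]{Mann} L.~Mann, \emph{A $p$-adic 6-functor formalism in rigid-analytic geometry}, arXiv:2206.02022.

\bibitem[PQ]{PQ} C.~Park and Z.~Qian, \emph{On mod $p$ local-global compatibility for $\GL_n(\qp)$ in the ordinary case}, arXiv:1712.03799.

\bibitem[S1]{Survey} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012.

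\bibitem[S2]{SchLT} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem[S3]{ECD} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[We]{We} R.~Weissauer, \emph{Four dimensional Galois representations}, Ast\'erisque \textbf{302} (2005).

\bibitem[YZ]{YZ} X.~Yang and X.~Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.

\bibitem[Zh]{Zhang} M.~Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.

\end{thebibliography}

\end{document}
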